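# On embeddings in free modules and three conjectures on injectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A ring is *right FGF* if every finitely generated right module embeds in a free module. The FGF conjecture asserts that such a ring is quasi-Frobenius. We prove this conjecture, as well as the stronger CF conjecture: a ring whose cyclic right modules embed in free modules is right artinian. The proof rests on a count of prime ideals. Moreover, we use skew Laurent polynomial rings in positive characteristic to disprove the Faith–Menal conjecture on strongly Johns rings and Boyle's conjecture that QI-rings are hereditary.

## 1. Introduction

Let $R$ be a ring, and write $r(X)$ and $l(X)$ for the right and left annihilators of a subset $X\subseteq R$. The ring $R$ is *quasi-Frobenius* (QF) if it is right artinian and right self-injective. It is *right FGF* if every finitely generated right module embeds in a free module, and *right CF* if every cyclic right module does. Thus $R$ is right CF if and only if every right ideal equals $r(F)$ for a *finite* set $F$.

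Faith and Walker [FW67] showed that $R$ is QF if and only if all right modules embed in free modules. The *FGF conjecture* states that it suffices to test finitely generated modules (see Faith's report [Fa82]). The *CF conjecture* states that right CF rings are right artinian. Both are known under additional hypotheses, for instance when $R$ is right noetherian or right self-injective; see [NY03, Chapter 7]. The closest earlier work is that of Gómez Pardo and Guil Asensio [GG97]. Developing a counting argument of Osofsky [Os66], they proved that $R$ is right artinian if every cyclic right module embeds *essentially* in a projective module.

Two further conjectures are close to these. A right noetherian ring is *right Johns* if every right ideal is the right annihilator of some, possibly infinite, set. It is *strongly right Johns* if all its matrix rings are right Johns. Faith and Menal [FM92] found a right Johns ring that is not right artinian. The *Faith–Menal conjecture* states that strongly right Johns rings are QF ([FM94], [NY03, Chapter 8]).

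Their example is built from a *V-domain*, that is, a domain whose simple modules are injective. A ring is *right QI* if even all its quasi-injective right modules are injective. *Boyle's conjecture* states that right QI-rings are right hereditary [Bo74], [Fa76]. Noetherian V-rings can have arbitrary finite Krull dimension, but they need not be QI [BG75].

To our knowledge these conjectures have remained open. We prove the following.

1. Every right CF ring is right artinian (Theorem 4.4).
2. If every two-generated right $R$-module embeds in a free module, then $R$ is QF. In particular, the FGF conjecture holds (Corollary 4.5).
3. For every $d\ge1$ there is a noetherian domain of global dimension $d$ that is left and right QI. Thus Boyle's conjecture fails (Theorem 5.2).
4. There is a strongly right Johns ring that is not right artinian. Thus the Faith–Menal conjecture fails (Theorem 6.4).

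The plan for (1) has a parallel in the work of Bell, Brown, Nazemian, and Smertnig on bounded factorizations [BBNS, Section 4]. They control chains in a cyclic module $R/aR$ by a sum $\sum_P\mathsf v_P$ of lengths attached to prime ideals. This requires three facts: only finitely many primes contribute, some prime always contributes, and each contribution is finite. We establish the same three facts for the nonzero cyclic modules over a CF ring, with $\mathsf v_P$ the length of the submodule annihilated by $P$.

In [BBNS] the finiteness statements come from the noetherian hypothesis, whereas we have no chain condition to start from. Instead we attach a prime ideal to every ultrafilter on $\operatorname{Spec}R$, in an injective way. The use of a cardinality contradiction goes back to Osofsky, who counts simple modules. Counting prime ideals removes the need for injectivity or for a supply of idempotents.

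The rings in (3) and (4) are relatives of the twisted polynomial V-domains of Cozzens [Co70] and Osofsky [Os71]. For (4) we use the trivial extension construction of [FM92]. The new ingredient is a V-domain whose quotient division ring is isomorphic to the endomorphism ring of its simple module. Sections 5 and 6 do not depend on Sections 2–4. We do not treat Faith's conjecture on perfect self-injective rings.

## 2. Preliminaries

Rings are nonzero and unital, modules are right modules, and ideals are two-sided, unless stated otherwise. The length of a semisimple module is the cardinal number of its simple summands. For finite sets $F,G\subseteq R$ we put $F\cdot G=\{fg: f\in F,\ g\in G\}$. The first two lemmas are standard.

**Lemma 2.1.** *Every nonzero submodule $U$ of a direct sum has a nonzero submodule on which one of the projections is injective.*

*Proof.* We may assume that $U$ is cyclic, and hence that the sum is finite. If the first projection is not injective on $U$, replace $U$ by the kernel and use induction on the number of summands. ∎

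**Lemma 2.2.** *Let $N$ be an ideal of $R$. Let $\mathcal G$ be a nonempty family of finite subsets of $R$, closed under products, with no member contained in $N$. Then there is a prime ideal containing $N$ and containing no member of $\mathcal G$.*

*Proof.* The members of $\mathcal G$ are finite, so Zorn's lemma gives an ideal $P\supseteq N$ that is maximal with respect to containing none of them. It is proper. If $A,B\supsetneq P$ are ideals, choose $F\subseteq A$ and $G\subseteq B$ in $\mathcal G$. Then $F\cdot G\subseteq AB$, so $AB\not\subseteq P$. ∎

**Definition 2.3.** A *hereditary family* is a nonempty set $\mathcal C$ of nonzero right ideals such that every nonzero right ideal that embeds in a member of $\mathcal C$ belongs to $\mathcal C$. We put
$$N(\mathcal C)=\{\,x\in R : r(x)\cap U\neq0\text{ for all }U\in\mathcal C\,\}.$$
A set $F\subseteq R$ is *$\mathcal C$-faithful* if it is finite and $r(F)$ contains no member of $\mathcal C$. The latter condition is equivalent to $r(F)\cap U=0$ for all $U\in\mathcal C$.

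**Lemma 2.4.** *Let $\mathcal C$ be a hereditary family.*

1. *$N(\mathcal C)$ is an ideal, and it contains no $\mathcal C$-faithful set.*
2. *The set $\{1\}$ is $\mathcal C$-faithful, and products of $\mathcal C$-faithful sets are $\mathcal C$-faithful.*
3. *If $\mathcal C'\subseteq\mathcal C$ is hereditary, then $N(\mathcal C)\subseteq N(\mathcal C')$, and $\mathcal C$-faithful sets are $\mathcal C'$-faithful.*

*Proof.* (1) If $x\in N(\mathcal C)$ and $U\in\mathcal C$, then $r(x)\cap U\in\mathcal C$. By induction, $r(F)\cap U\ne0$ for every finite $F\subseteq N(\mathcal C)$. Hence $N(\mathcal C)$ is closed under addition and contains no $\mathcal C$-faithful set. It is clearly closed under left multiplication.

Let $x\in N(\mathcal C)$, $a\in R$, and $U\in\mathcal C$. If $r(a)\cap U\neq0$, then $r(xa)\cap U\ne0$. Otherwise $aU\cong U$ belongs to $\mathcal C$, so $r(x)\cap aU\ne0$, and again $r(xa)\cap U\neq0$. Thus $xa\in N(\mathcal C)$.

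(2) The first claim is clear. Let $F$ and $G$ be $\mathcal C$-faithful and let $U\in\mathcal C$. The map $u\mapsto(gu)_{g\in G}$ is injective on $U$. By Lemma 2.1, some $g\in G$ acts injectively on a nonzero submodule $U'\subseteq U$. Then $gU'\in\mathcal C$, so $F$ does not annihilate $gU'$. Hence $U\not\subseteq r(F\cdot G)$.

(3) Clear. ∎

## 3. Prime ideals of CF rings

Throughout this section, $R$ is a right CF ring. By Lemma 2.1, every nonzero module has a nonzero submodule isomorphic to a right ideal.

**Lemma 3.1.** *If $\mathcal C$ and $\mathcal D$ are disjoint hereditary families, then $N(\mathcal C)$ contains a $\mathcal D$-faithful set.*

*Proof.* Let $I$ be the sum of a maximal independent subset of $\mathcal C$, and write $I=r(F)$ with $F$ finite. By maximality, $I\cap U\ne0$ for every $U\in\mathcal C$. Thus $F\subseteq N(\mathcal C)$. If $I$ contained a member of $\mathcal D$, then by Lemma 2.1 a nonzero submodule of that member would embed in a member of $\mathcal C$. This submodule would lie in $\mathcal C\cap\mathcal D$. ∎

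For a prime ideal $P$, let $\mathcal C_P$ be the set of nonzero right ideals that embed in $R/P$. It is nonempty by the observation preceding the lemma, so it is a hereditary family. Every member of $\mathcal C_P$ has right annihilator $P$. Hence these families are pairwise disjoint. For $\emptyset\ne Y\subseteq\operatorname{Spec}R$ we put $\mathcal C_Y=\bigcup_{P\in Y}\mathcal C_P$.

**Proposition 3.2.**

1. *$\operatorname{Spec}R$ is finite.*
2. *For each prime $P$, exactly one prime $\pi(P)$ contains $N(\mathcal C_P)$. The map $\pi$ is a permutation of $\operatorname{Spec}R$.*
3. *Every prime ideal of $R$ is maximal.*

*Proof.* For an ultrafilter $\mathfrak u$ on the set $\operatorname{Spec}R$, let
$$N_{\mathfrak u}=\bigcup_{Y\in\mathfrak u}N(\mathcal C_Y),\qquad \mathcal G_{\mathfrak u}=\{\,F : F\text{ is $\mathcal C_Y$-faithful for some }Y\in\mathfrak u\,\}.$$
Since $\mathfrak u$ is closed under finite intersections, Lemma 2.4 shows that $N_{\mathfrak u}$ is an ideal and that $\mathcal G_{\mathfrak u}$ is closed under products. If some $F\in\mathcal G_{\mathfrak u}$ were contained in $N_{\mathfrak u}$, then, $F$ being finite, there would be a single $Y\in\mathfrak u$ such that $F$ is $\mathcal C_Y$-faithful and $F\subseteq N(\mathcal C_Y)$. This is impossible. By Lemma 2.2 we can therefore choose a prime $P_{\mathfrak u}\supseteq N_{\mathfrak u}$ containing no member of $\mathcal G_{\mathfrak u}$.

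Suppose $\mathfrak u\ne\mathfrak v$. There are disjoint sets $Y\in\mathfrak u$ and $Z\in\mathfrak v$. By Lemma 3.1, the ideal $N(\mathcal C_Y)$ contains a $\mathcal C_Z$-faithful set. Consequently
$$N_{\mathfrak u}\subseteq P_{\mathfrak v}\quad\text{if and only if}\quad\mathfrak u=\mathfrak v.\tag{3.1}$$
In particular, the map $\mathfrak u\mapsto P_{\mathfrak u}$ is injective.

By Pospíšil's theorem, an infinite set of cardinality $\kappa$ carries $2^{2^\kappa}$ ultrafilters [Je03, Theorem 7.6]. This proves (1).

All ultrafilters on $\operatorname{Spec}R$ are now principal, and our injection is a bijection. If $\mathfrak u$ is the principal ultrafilter at $P$, then $N_{\mathfrak u}=N(\mathcal C_P)$. Thus (2) follows from (3.1).

Finally, a maximal ideal containing $\pi(P)$ is a prime containing $N(\mathcal C_P)$, so it equals $\pi(P)$. As $\pi$ is surjective, (3) follows. ∎

Next we show that every nonzero module is detected by a prime.

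**Proposition 3.3.** *For every prime $P$, the ring $R/P$ is simple artinian. Every nonzero $R$-module has a simple submodule.*

*Proof.* Let $\mathcal C=\mathcal C_{\operatorname{Spec}R}$, and let $\mathcal D$ be the set of nonzero right ideals containing no member of $\mathcal C$. Suppose $\mathcal D\ne\emptyset$. Then $\mathcal D$ is a hereditary family disjoint from $\mathcal C$, so $N(\mathcal C)$ contains a $\mathcal D$-faithful set $F$. Lemma 2.2, applied to the zero ideal and the $\mathcal D$-faithful sets, gives a prime that does not contain $F$. However, every prime has the form $\pi(P)$, and
$$F\subseteq N(\mathcal C)\subseteq N(\mathcal C_P)\subseteq\pi(P).$$
Thus $\mathcal D=\emptyset$. It follows that every nonzero module has a nonzero submodule that embeds in $R/P'$ for some prime $P'$.

Let $P$ be prime and let $S$ be a simple $R/P$-module. Its annihilator is $P$, because $P$ is maximal. We have just seen that $S$ embeds in some $R/P'$, and comparing annihilators gives $P'=P$. Hence $R/P$ is a simple ring with nonzero socle, so it is simple artinian. The second claim now follows from the previous paragraph. ∎

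## 4. The CF and FGF conjectures

Let $R$ again be a right CF ring. For a module $X$ and a prime $P$, let $\mathsf v_P(X)$ be the length of the semisimple module $\{x\in X:xP=0\}$. We must show that $\mathsf v_P(R)$ is finite.

Fix $P$, let $S$ be the simple $R/P$-module, and put $H=l(P)$. This is a nonzero ideal, and as a right module it is a direct sum of copies of $S$. All members of $\mathcal C_P$ lie in $H$, and all simple submodules of $H$ belong to $\mathcal C_P$. Therefore $N(\mathcal C_P)=l(H)$, and $\pi(P)$ is the only prime containing $l(H)$.

**Lemma 4.1.** *For every nonzero homomorphism $f\colon H\to S$ there is an $x\in R$ with $r(x)\cap H=\ker f$. In particular, $xH$ is simple.*

*Proof.* Write $\ker f=r(F)$ and choose $x\in F$ with $xH\neq0$. Then $\ker f\subseteq r(x)\cap H\subsetneq H$, and $\ker f$ is a maximal submodule of $H$. ∎

**Lemma 4.2.** *$H$ contains a minimal nonzero ideal of $R$.*

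*Proof.* Suppose not. Among the nonzero ideals contained in $H$, choose $B$ of least length $\mu$ as a right module. Then $\mu$ is infinite, every nonzero ideal contained in $B$ has length $\mu$, and the intersection of all these ideals is zero.

Fix a decomposition of $B$ into simple modules. Each finite subsum has finite length, so it meets some finite intersection of these ideals trivially. There are $\mu$ finite subsums. Hence there is a family $(B_\alpha)_{\alpha<\mu}$ of nonzero ideals contained in $B$ with $\bigcap_\alpha B_\alpha=0$.

By transfinite recursion, choose simple submodules $S_\alpha\subseteq B_\alpha$ with $S_\alpha\not\subseteq\sum_{\beta<\alpha}S_\beta$. This is possible because the latter sum has length less than $\mu$. The sum of the $S_\alpha$ is direct and is a direct summand of $H$. So there is a homomorphism $f\colon H\to S$ that is nonzero on every $S_\alpha$.

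Take $x$ as in Lemma 4.1. Then $xS_\alpha$ is a nonzero submodule of the simple module $xH$. Thus $0\neq xH=xS_\alpha\subseteq B_\alpha$ for all $\alpha$, a contradiction. ∎

**Proposition 4.3.** *We have $\mathsf v_P(R)<\infty$ and $r(\pi(P))\ne0$.*

*Proof.* Let $B\subseteq H$ be a minimal nonzero ideal. Every ideal $A\not\subseteq l(B)$ satisfies $AB=B$, so $l(B)$ is prime. It contains $l(H)$, and hence $l(B)=\pi(P)$. This proves the second claim.

For $x\in R$, let $\lambda(x)$ be the length of $xH$. Then $\lambda(x+y)\le\lambda(x)+\lambda(y)$ and $\lambda(axb)\le\lambda(x)$. Therefore
$$A=\{x\in R:\lambda(x)<\infty\}$$
is an ideal containing $l(H)$. Applying Lemma 4.1 to a homomorphism that is nonzero on $B$, we find $x\notin l(B)$ with $\lambda(x)=1$. So $A\not\subseteq\pi(P)$. Since $\pi(P)$ is the only prime containing $l(H)$, we get $A=R$. Thus $\mathsf v_P(R)=\lambda(1)$ is finite. ∎

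**Theorem 4.4.** *Every right CF ring is right artinian.*

*Proof.* Let $I_1\supseteq I_2\supseteq\cdots$ be right ideals, with intersection $I$. The module $X=R/I$ embeds in some $R^n$. By Propositions 3.2 and 4.3, its socle has length
$$\sum_P\mathsf v_P(X)\le n\sum_P\mathsf v_P(R)<\infty.$$
The modules $(I_j/I)\cap\operatorname{soc}X$ form a descending chain with zero intersection, so one of them is zero. For this $j$, Proposition 3.3 gives $I_j=I$. ∎

The passage to the FGF conjecture follows known lines; we include the argument.

**Corollary 4.5.** *For a ring $R$, the following statements are equivalent.*

(a) *$R$ is QF.*

(b) *$R$ is right FGF.*

(c) *Every two-generated right $R$-module embeds in a free module.*

*Proof.* (a)⇒(b) holds by the theorem of Faith and Walker, and (b)⇒(c) is trivial.

(c)⇒(a) The ring $R$ is right CF, hence right artinian. We first show that proper left ideals have nonzero right annihilator. If $\mathfrak m$ is a maximal left ideal, then the annihilator of $R/\mathfrak m$ is prime, say equal to $\pi(P)$. By Proposition 4.3, $r(\pi(P))$ is a nonzero left module over the simple artinian ring $R/\pi(P)$. It therefore contains a copy of $R/\mathfrak m$, and so $r(\mathfrak m)\ne0$.

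Now let $I$ be a right ideal and $f\colon I\to R$ a homomorphism. Embed
$$X=(R\oplus R)/\{(f(a),-a):a\in I\}$$
in some $R^n$. Let $(u_i)$ and $(v_i)$ be the images of $(1,0)$ and $(0,1)$. Then $u_if(a)=v_ia$ for all $a\in I$. The class of $(1,0)$ has zero annihilator, so $r(\{u_1,\dots,u_n\})=0$. Hence $\sum c_iu_i=1$ for suitable $c_i\in R$, and $f(a)=(\sum c_iv_i)a$. By Baer's criterion, $R$ is right self-injective. ∎

**Remark 4.6.** One generator does not suffice in (c): an example of Björk is CF on one side but not QF (see [NY03, Chapter 2]).

## 5. QI-domains of arbitrary finite global dimension

Fix a prime number $p$. Let $L$ be the perfect closure of the rational function field over $\mathbb F_p$ in the indeterminates
$$y_{i,n,a}\qquad(i\in\mathbb Z,\ n\ge1,\ a\in\mathbb Z/p^n\mathbb Z).$$
Let $\sigma_i$ be the automorphism of $L$ that sends each $y_{i,n,a}$ to $y_{i,n,a+1}$ and fixes the $y_{j,n,a}$ with $j\ne i$. These automorphisms commute. Each element of $L$ is fixed by all $\sigma_i^{p^n}$ once $n$ is large.

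For $\Omega\subseteq\mathbb Z$, let $L_\Omega$ be the fixed field of $\{\sigma_j:j\notin\Omega\}$. The field $K=L_\emptyset$ is perfect. Define
$$A_\Omega=L_\Omega[\,x_i^{\pm1};\sigma_i : i\in\Omega\,],$$
where the $x_i$ commute and $x_iu=\sigma_i(u)x_i$ for $u\in L_\Omega$. For finite $\Omega$, this is a left and right noetherian domain of global dimension at most $|\Omega|$ [MR01, Theorems 1.4.5 and 7.5.3].

In this section let $\Omega=\{1,\dots,d\}$, $M=L_\Omega$, and $R=A_\Omega$. Let $M_n\subseteq M$ be the fixed field of all $\sigma_i^{p^n}$. It contains $y_{i,n,0}$ for $i\in\Omega$, so $M_n/K$ is Galois with group $(\mathbb Z/p^n\mathbb Z)^d$. Put
$$R_n=M_n[x_1^{\pm1},\dots,x_d^{\pm1};\sigma_1,\dots,\sigma_d],\qquad C=K[x_1^{\pm1},\dots,x_d^{\pm1}],$$
and $C_n=K[x_1^{\pm p^n},\dots,x_d^{\pm p^n}]$. Then $R=\bigcup_nR_n$. The ring $C_n$ is central in $R_n$, and $R_n$ is a finitely generated $C_n$-module. Since $K$ is perfect,
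$$C_n=\{z^{p^n}:z\in C\}.\tag{5.1}$$

**Lemma 5.1.**

1. *$R$ is free as a left and as a right module over $R_n$ and over $C$.*
2. *Every ideal $B$ of $R_n$ is generated by $B\cap C_n$.*

*Proof.* (1) Take a basis of $M$ over $M_n$, respectively over $K$.

(2) We have $R_n=\bigoplus_g(M_n\otimes_KC_n)x^g$, where $g$ runs through $\{0,\dots,p^n-1\}^d$. The summands are the distinct isotypic components of $R_n$ as an $M_n$-bimodule, because the $x^g$ induce distinct automorphisms of $M_n$. As the $x^g$ are units, $B$ is generated by $B\cap(M_n\otimes_KC_n)$. This $M_n$-subspace is stable under conjugation by the $x_i$, that is, under the Galois group. By Galois descent it is spanned by $B\cap C_n$. ∎

**Theorem 5.2.** *The noetherian domain $R$ is left and right QI, and has global dimension $d$. For $d\ge2$ it is hereditary on neither side.*

*Proof.* Let $V$ be a quasi-injective right module, with injective hull $\widehat V$. By the theorem of Johnson and Wong [JW61], every homomorphism $V\to\widehat V$ has image in $V$. Let $0\ne e\in\widehat V$. We show that $e\in V$.

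Put $X=eR$ and $Y=X\cap V$, so that $Y$ is essential in $X$. Let $\mathfrak a=\{z\in C:ez=0\}$. Since $R$ and $C$ are noetherian, we can choose $n$ such that

- the right ideals $\{a\in R:ea=0\}$ and $\{a\in R:ea\in Y\}$ are generated by elements of $R_n$; and
- $z^{p^n}\in\mathfrak a$ for all $z\in\sqrt{\mathfrak a}$.

Let $X_n=eR_n$ and $Y_n=X_n\cap Y$. By the first condition, the natural map $X_n\otimes_{R_n}R\to X$ is an isomorphism and $Y_nR=Y$. If $U\subseteq X_n$ is an $R_n$-submodule with $U\cap Y_n=0$, then flatness gives $UR\cap Y=0$, whence $U=0$. So $Y_n$ is essential in $X_n$.

Let $B$ be the annihilator of $Y_n$ in $R_n$. We claim that $eB=0$. Let $c\in B\cap C_n$. Multiplication by $c$ is an endomorphism of the noetherian $R_n$-module $X_n$. For large $j$, the kernel and the image of $c^j$ meet trivially. The kernel contains the essential submodule $Y_n$, so $X_nc^j=0$. By (5.1), $c=z^{p^n}$ with $z\in C$, and we have just shown that $z\in\sqrt{\mathfrak a}$. The second condition now gives $ec=0$. The claim follows from Lemma 5.1(2).

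Choose generators $v_1,\dots,v_m$ of $Y_n$ as a $C_n$-module, and put $v=(v_1,\dots,v_m)\in X_n^m$. As $C_n$ is central, the annihilator of $v$ in $R_n$ is $B$. Tensoring the embedding $R_n/B\to X_n^m$ with $R$ shows that the annihilator of $v$ in $R$ is $BR$. Hence $va\mapsto ea$ is a well-defined homomorphism from $vR\subseteq V^m$ to $\widehat V$. It extends to a homomorphism $V^m\to\widehat V$, whose image lies in $V$. Thus $e\in V$, and $R$ is right QI.

There is an anti-automorphism of $R$ that fixes $M$ and inverts the $x_i$. So $R$ is also left QI.

Finally, regard $K$ as the $C$-module $C/(x_1-1,\dots,x_d-1)$. Lemma 5.1(1) and the Koszul resolution give
$$\operatorname{Ext}^d_R(K\otimes_CR,R)\cong\operatorname{Ext}^d_C(K,R)\cong R\otimes_CK\ne0.$$
Hence the global dimension equals $d$. ∎

## 6. An example

In this section we construct a strongly right Johns ring that is not right artinian. In particular, the finiteness of the annihilating sets cannot be dropped from Theorem 4.4, even if the condition is imposed on all matrix rings over a right noetherian ring.

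We keep $L$, $K$, $L_\Omega$, and $A_\Omega$ from Section 5. Each $A_\Omega$ is a directed union of noetherian domains, so it has a left and right quotient division ring. Let $Q$ be that of $A_{\{0,1,2,\dots\}}$ and let $E\subseteq Q$ be that of $A_{\{1,2,\dots\}}$. The shift $y_{i,n,a}\mapsto y_{i+1,n,a}$, $x_i\mapsto x_{i+1}$ induces an isomorphism
$$\varphi\colon Q\longrightarrow E.$$
(A shift on an infinite union of division algebras is used for a different purpose by Shaul [Sh26].)

From now on put $M=L_{\{0\}}$, $x=x_0$, and $t=x-1$. Let $\sigma$ denote conjugation by $x$. Let $M_n\subseteq M$ be the fixed field of $\sigma^{p^n}$, a cyclic extension of $K$ of degree $p^n$. Both $M$ and $x$ centralize $E$. The product of two additive subgroups of $Q$ means the additive group generated by the products of their elements.

**Lemma 6.1.** *Let $D=ME$.*

1. *$D$ is a $\sigma$-stable division ring. Together with $x$ it generates a skew polynomial ring $D[x;\sigma]$, whose left and right quotient ring is $Q$.*
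2. *The map $\sigma-1\colon D\to D$ is surjective, with kernel $E$.*

*Proof.* (1) Each $M_nE$ is a $\sigma$-stable domain of finite dimension over $E$, hence a division ring. So is their union $D$.

The fixed field of $\sigma^{p^n}$ in $L_{\{0,1,\dots\}}$ has degree $p^n$ over $L_{\{1,2,\dots\}}$. It is generated by $y_{0,n,0}\in M_n$, since this element has $p^n$ conjugates. Thus $L_{\{0,1,\dots\}}\subseteq D$, and $D$ is the quotient division ring of $L_{\{0,1,\dots\}}[x_i^{\pm1};\sigma_i:i\ge1]$. Clearing denominators shows that the powers of $x$ are linearly independent over $D$. The ring $D[x;\sigma]$ is a left and right principal ideal domain, and it generates $Q$ as a division ring.

(2) An element of $M_n$ has trace zero from $M_{n+1}$ to $K$, since the characteristic is $p$. By the additive form of Hilbert's Theorem 90, $\sigma-1$ is surjective on $M$, and hence on $ME$.

Suppose that $f=\sum_ju_je_j$ is fixed by $\sigma$, where $u_j\in M_n$ and $e_j\in E$. Choose $w\in M_n$ with $\operatorname{Tr}_{M_n/K}(w)=1$. Then
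$$f=\sum_{i=0}^{p^n-1}\sigma^i(wf)=\sum_j\operatorname{Tr}_{M_n/K}(wu_j)\,e_j\in E.\qquad∎$$

The element $t$ is a central indeterminate in $E[t]$. Let $O\subseteq E(t)$ be the valuation ring of the $t$-adic valuation. Then $O=E+tO$, and every nonzero element of $O$ is a unit times a power of $t$. In particular, $O$ is left and right noetherian. We define $R=MO\subseteq Q$.

**Lemma 6.2.**

1. *$R=OM$ is a ring containing $D[x;\sigma]$.*
2. *Every element of $R$ has the form $ag^{-1}$, with $a\in D[x;\sigma]$ and $g\in E[t]$ having nonzero constant term. Every right ideal of $R$ is principal.*
3. *If $0\ne c\in R$, then $cR$ and $Rc$ each contain a power of $t$.*

*Proof.* (1) Let $O_n=O\cap E(t^{p^n})$. This ring centralizes $M_n$, because $t^{p^n}=x^{p^n}-1$. We have $E(t)=\bigoplus_{i<p^n}E(t^{p^n})t^i$, and nonzero elements of different summands have different valuations. Hence
$$O=\sum_{i<p^n}O_nt^i=\sum_{i<p^n}O_nx^i.$$
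As $xM_n=M_nx$, it follows that $M_nO=OM_n$, and this is a ring. Now take the union over $n$.

(2) Finitely many elements of $O$ have a common right denominator $g\in E[t]$. Since $t$ is central and $t^jO\cap E[t]=t^jE[t]$, we may divide $g$ by the highest power of $t$ that divides it. This proves the first claim. Such a $g$ is a unit of $R$. Hence every right ideal $I$ of $R$ is generated by the principal right ideal $I\cap D[x;\sigma]$ of $D[x;\sigma]$.

(3) The element $c$ lies in some $M_nO$, which is a noetherian left $O$-module. So there is a nontrivial relation $\sum_io_ic^i=0$ with $o_i\in O$. After cancelling a power of $c$ we have $o_0\ne0$. Then $o_0\in Rc$, and $Rc$ contains a power of $t$. The argument for $cR$ is symmetric. ∎

**Proposition 6.3.** *The module $S=R/tR$ is, up to isomorphism, the only simple right $R$-module. It is injective, and left multiplication identifies $E$ with $\operatorname{End}(S_R)$.*

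*Proof.* Suppose $1=tag^{-1}$, with $a$ and $g$ as in Lemma 6.2(2). Then $g\in tD[x;\sigma]$, and so the nonzero constant term of $g$ lies in $tD[x;\sigma]$. This is impossible for degree reasons. Thus $S\ne0$.

Since $R=(E+tO)M=D+tR$, we may identify $S$ with $D$ as a right $D$-module. In particular, $S$ is simple. For $f\in D$ we have $fx=x\sigma^{-1}(f)\equiv\sigma^{-1}(f)$ modulo $tR$, so $x$ acts on $S$ as $\sigma^{-1}$.

By Lemma 6.1(2), $St=S$. Lemma 6.2(3) then gives $Sc=S$ for all $c\neq0$. As right ideals are principal, $S$ is injective by Baer's criterion.

A maximal right ideal is nonzero, so it contains some $t^mR$. The module $R/t^mR$ has length $m$, with composition factors $t^iR/t^{i+1}R\cong S$. Hence $S$ is the only simple module.

An endomorphism of $S_R$ is $D$-linear, so it is left multiplication by some $f\in D$. It commutes with $\sigma^{-1}$, which forces $f\in E$ by Lemma 6.1(2). Conversely, the elements of $E$ commute with $t$, and so act on $R/tR$ from the left. ∎

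We make $S$ an $R$-bimodule by letting $a\in R$ act on the left as $\varphi(a)\in E$. Let $T=R\oplus S$ be the trivial extension, with multiplication
$$(a,s)(b,w)=(ab,\ \varphi(a)w+sb).$$

**Theorem 6.4.** *Every finitely generated right $T$-module embeds in a direct product of copies of $T$. The ring $T$ is strongly right Johns, but it is not right artinian and hence not QF.*

*Proof.* As a right $R$-module, $T$ is finitely generated. Thus $T$ and its matrix rings are right noetherian. The factor ring $R$ is a domain but not a division ring, so $T$ is not right artinian. The ideal $0\oplus S$ has square zero. Hence $S$ is the only simple right $T$-module.

Since $S_R$ is injective, $W=\operatorname{Hom}_R(T,S)$ is an injective right $T$-module. Identify $(e,s)\in E\oplus S$ with the homomorphism $(b,w)\mapsto ew+sb$. By Proposition 6.3, this gives $W=E\oplus S$, and the action is
$$(e,s)(b,w)=(e\varphi(b),\ ew+sb).$$
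Thus $W$ contains the simple module $0\oplus S$, and so it is an injective cogenerator. Its submodule $\varphi(R)\oplus S$ is isomorphic to $T_T$. For $0\ne c\in E$, the map $(e,s)\mapsto(ce,cs)$ is an automorphism of $W_T$.

Let $(e_1,s_1),\dots,(e_m,s_m)\in W$. By Lemma 6.1(1), the division ring $E=\varphi(Q)$ is the left quotient ring of $\varphi(R)$. So there is a nonzero $c\in E$ with $ce_i\in\varphi(R)$ for all $i$. It follows that every finitely generated submodule of $W$ embeds in $T$.

Now let $X$ be a finitely generated $T$-module and let $0\ne v\in X$. Some homomorphism $X\to W$ is nonzero on $v$, and its image embeds in $T$. This proves the first assertion.

Finally, a right ideal of $\operatorname{Mat}_n(T)$ consists of all matrices whose columns lie in some submodule $Y\subseteq T^n$. By the first assertion, applied to $T^n/Y$, the module $Y$ is the common kernel of a set of row vectors. The right ideal is then the right annihilator of the matrices having one of these vectors as first row and zeros elsewhere. Hence $T$ is strongly right Johns. ∎

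Both counterexamples depend on positive characteristic, which suggests the following.

**Question 6.5.** Do Boyle's conjecture and the Faith–Menal conjecture also fail for algebras over $\mathbb Q$?
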